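\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{An Alexander--Hirschowitz theorem for several algebraic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parbox{12cm}{\small
We determine, for all $n,d,r,s$, the dimension of the family of
$r$-dimensional spaces of forms of degree $d$ in $n+1$ variables which lie in
the span of $s$ powers of linear forms. For $r\ge2$ the parameter count is
correct, apart from two sporadic cases and one series of nets of quadrics. This
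proves the conjecture of Abo and Brambilla on secant varieties of
Segre--Veronese varieties in every bidegree $(1,d)$, including $(1,2)$.}
\medskip

\section{Introduction}
How many linear forms are needed, if each of $r$ general forms of degree $d$ is
to be a combination of their $d$-th powers? For one form the answer is given by
the Alexander--Hirschowitz theorem. Carlini and Chipalkatti \cite{CC} reduced
the problem for several forms to an interpolation problem, solved it in a
number of cases, and asked for an analogue of that theorem. We prove one here,
with no restriction on the parameters.

We keep the notation of \cite{CC}. Let $V$ be a complex vector space of
dimension $n+1\ge2$, let $S_d=\operatorname{Sym}^dV$, and put
$N=\binom{n+d}{d}$. For $r\le s\le N$, let
$\Sigma=\Sigma(n,d,r,s)\subseteq G(r,S_d)$ be the set of subspaces contained in
the span of $s$ independent powers $Q_1^d,\dots,Q_s^d$, where $Q_i\in V$.
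Counting parameters gives
\begin{equation}\label{bound}
\dim\Sigma\le\min\{N_1,N_2\},\qquad N_1=sn+r(s-r),\quad N_2=r(N-r).
\end{equation}
The difference between the two sides is the deficiency $\delta(\Sigma)$.

\begin{Theorem}[Alexander--Hirschowitz \cite{AH}]\label{AH}
Let $r=1$ and $d\ge3$. Then $\delta(\Sigma)=0$, unless $(n,d,s)$ is $(2,4,5)$,
$(3,4,9)$, $(4,3,7)$ or $(4,4,14)$. In these cases $N_1\ge N_2$ and
$\delta(\Sigma)=1$.
\end{Theorem}

Our result is the following.

\begin{Theorem}\label{main}
Let $d\ge2$ and $2\le r\le s\le N$. Then equality holds in \eqref{bound},
unless $(n,d,r,s)$ is
\[
(2,3,2,5),\qquad(3,2,5,6),\qquad\text{or}\qquad
\bigl(n,2,3,\tfrac{3n+1}2\bigr)\ \text{ with $n\ge3$ odd.}
\]
In each of these cases $\delta(\Sigma)=1$.
\end{Theorem}

\begin{Corollary}
Let $d\ge2$ and $2\le r\le N$. The least number of $d$-th powers whose span
contains $r$ general forms is $\max\{r,\lceil rN/(r+n)\rceil\}$. The only
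exceptions are two plane cubics, and three quadrics in $\P^n$ with $n\ge3$ odd,
which need one more.
\end{Corollary}

By an observation of Terracini (see \cite{DF}), $\delta(\Sigma)$ is also the
defect of the $s$-th secant variety of $\P^{r-1}\times\P^n$ embedded by
$\mathcal O(1,d)$. The range $s<r$ is elementary (Lemma \ref{basic}(c)), so we
obtain the following.

\begin{Corollary}
For $r,d\ge2$, the $s$-th secant variety of
$(\P^{r-1}\times\P^n,\mathcal O(1,d))$ is defective if and only if either
$N-n<s<\min\{r,N\}$, or $(n,d,r,s)$ is listed in Theorem \ref{main}.
\end{Corollary}

The exceptions were all known (see \cite{CC,O}), and Abo and Brambilla
\cite{AB1,AB2} conjectured that there are no others. The conjecture had been
proved for $n=1$ in \cite{CC}, for $n=r=2$ in \cite{DF}, and for $r=2$ by
Ballico, Bernardi and Catalisano \cite{BBC}. For $d\ge3$, Bernardi, Carlini and
Catalisano \cite{BCC} settled all $s$ except those lying between the two
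multiples of $r$ nearest to $rN/(r+n)$. The general bounds of \cite{TC} also
leave an interval around this value. For quadrics, the conjecture was known for
$r\le3$ \cite{AB1}, for $r=n+1,n+2$ \cite{A}, and for $n$ at least of the order
of $r^3$, by \cite{AB1} and a computer-assisted theorem of Dole\v z\'alek and
Ken \cite{DK}. The theorem of Galuppi and Oneto \cite{GO} concerns bidegrees at
least $(3,3)$ and does not apply here.

Besides Theorem \ref{AH} and results of \cite{CC}, our proof uses two of these
statements: Theorem \ref{main} for $r=2$, $d\ge3$ \cite{BBC}, and for the
single quadruple $(6,2,7,15)$ \cite{A}. It involves no new machine computation
of ranks. There are two finite checks of inequalities between small integers,
both described explicitly.

In \S2 we set up an interpolation problem and several ways of specialising it.
Quadrics, which are the hardest case, occupy \S3. The main idea is that two
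singular points of a single quadric impose one redundant condition, and that in
a system of quadrics this condition can be handed to another member. By
routing these conditions we balance the members exactly. In \S4 we deduce the
theorem for $d\ge3$, and \S5 deals with the exceptions.

\section{groves and their specialisations}
\subsection{Groves with additional base points}
Let $Q_1,\dots,Q_{s+t}\in V$ and $p_1,\dots,p_s\in\C^r$ be general. We call the
first $s$ points \emph{marked} and the other $t$ \emph{plain}. Let
$h=h(n,d;r,s,t)$ be the dimension of the space of forms $u(p;Q)$ of bidegree
$(1,d)$ on $\C^r\times V$ such that
\[
u(\,\cdot\,;Q_i)=0\quad(i\le s+t),\qquad
u(p_i;\,\cdot\,)\text{ is singular at }Q_i\quad(i\le s).
\]
A plain point imposes $r$ conditions and a marked point $r+n$. Put
\[
k=N-s-t,\qquad\Delta=rk-sn,
\]
and write $a^+=\max\{a,0\}$. Then $h\ge\Delta^+$.

\begin{Definition}
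The case $(n,d;r,s,t)$ is \emph{regular} if $h=\Delta^+$.
\end{Definition}

For $t=0$, the nonzero forms $u$, up to scalars, are the groves of \cite{CC},
and $h$ is the codimension of $\Sigma$ in $G(r,S_d)$ by
\cite[Theorem 2.1]{CC}. Since then $\Delta=N_2-N_1$, regularity means that
$\delta(\Sigma)=0$.

We will bound $h$ from above by specialising the data. We also use constantly
that general points of an irreducible variety impose independent conditions on
a linear system on it, until the system is empty.

Let $e_1,\dots,e_r$ be the standard basis of $\C^r$. We call an index
$\alpha\le r$ a \emph{colour}, and write $f_\alpha=u(e_\alpha;\cdot\,)$. A
\emph{splitting} is a decomposition $(r,s)=\sum(r_i,s_i)$ in which the numbers
$r_ik-s_in$ are all $\ge0$ or all $\le0$. Its \emph{parts} are the cases
$(n,d;r_i,s_i,t+s-s_i)$, which have the same $k$. This device comes from
\cite{AOP,AB1}.

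\begin{Lemma}\label{basic}
{\rm(a)} If a case with $\Delta\ge0$ is regular, it remains so after deleting a
plain point or unmarking a marked one. If a case with $\Delta\le0$ is regular,
it remains so after the inverse operations.

{\rm(b)} A case which splits into regular parts is regular.

{\rm(c)} If $s\le r$, then $h=s(k-n)^++(r-s)k^+$. In particular a case is
regular if $s\le r$ and $k\ge n$, or if $s\ge r$ and $k\le n$.

{\rm(d)} A case with $r=1$, $d\ge3$ is regular if $t>0$, or $\Delta>0$, or
$n=1$.
\end{Lemma}
\begin{proof}
In (a) we remove conditions from an independent set, or add conditions to a set
with no nonzero solution. For (b), take $s_i$ of the vectors $p$ in the $i$-th
summand of $\C^r=\bigoplus\C^{r_i}$. In (c) we may assume that $p_i=e_i$, so
that each $f_\alpha$ has at most one assigned singular point; the last
assertion follows from the case $s=r$ and (a). Part (d) follows from Theorem
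\ref{AH}.
\end{proof}

\subsection{Moving conditions between colours}
Let $d=2$, and identify quadrics with symmetric bilinear forms. Divide the
marked points into ordered \emph{blocks} $P_1,\dots,P_r$. The complete graph on
a block $v_1,\dots,v_a$ is the union of the \emph{stars} $\{v_iv_j:j>i\}$,
which have $a-1,\dots,1$ edges. Give each star of $P_\alpha$ a colour different
from $\alpha$. Let $\Gamma_\alpha$ be the graph formed by all stars of colour
$\alpha$, and $|\Gamma_\alpha|$ its number of edges.

A graph is \emph{free in dimension $m$} if, when its vertices $v_i$ are general
vectors in $\C^m$, the squares $v_i^2$ and the products $v_iv_j$ along its
edges are linearly independent in $\operatorname{Sym}^2\C^m$. This holds if it
has at most $m$ vertices.

\begin{Lemma}\label{edges}
Let $L_\alpha$ be the space of quadrics $f$ which pass through all $s+t$
points, are singular on $P_\alpha$, and satisfy $f(v_i,v_j)=0$ for every edge
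of $\Gamma_\alpha$. Then $h\le\sum\dim L_\alpha$. If $a=|P_\alpha|$ and
$\Gamma_\alpha$ is free in dimension $n+1-a$, then
\[
\dim L_\alpha=\bigl(k-an+\tbinom a2-|\Gamma_\alpha|\bigr)^+.
\]
\end{Lemma}
\begin{proof}
Mark the $i$-th point of $P_\alpha$ with $p_i=e_\alpha+\tau^ie_{c(i)}$, where
$c(i)$ is the colour of its star (any colour, for the last point). For $i<j$ we
have
\[
0=u(p_i;v_i,v_j)-u(p_j;v_i,v_j)
=\tau^if_{c(i)}(v_i,v_j)-\tau^jf_{c(j)}(v_i,v_j).
\]
Divide by $\tau^i$ and let $\tau\to0$. The limit of the space of solutions lies
in $\bigoplus L_\alpha$. For the formula, regard the elements of $L_\alpha$ as
quadrics on $V/\langle P_\alpha\rangle$, and impose first the conditions coming
from $\Gamma_\alpha$ and its vertices, then the remaining general points.
\end{proof}

For $d\ge3$ the next lemma is in \cite{BCC}.

\begin{Lemma}\label{multiple}
If $d\ge1$, $r\ge2$ and $r$ divides $s$, then the case is regular.
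\end{Lemma}
\begin{proof}
Let $s=qr$; we may assume $q\ge1$. For $d=1$ use Lemma \ref{basic}(c), and for
$d\ge3$ split into $r$ parts $(1,q)$. For $d=2$, take blocks of size $q$ and
give colour $\alpha$ to all stars of $P_{\alpha-1}$, indices being read modulo
$r$. If $2q\le n+1$, then $\dim L_\alpha=(k-qn)^+$. Otherwise
$P_{\alpha-1}\cup P_\alpha$ spans $V$, and $L_\alpha=0$.
\end{proof}

\subsection{Specialisation to a linear subspace}
Choose coordinates $(x,y)$ on $V$, where $x$ and $y$ are groups of variables,
and let $\Pi=\{y=0\}\simeq\P^{n'}$. Put $s'$ marked and $t'$ plain points on
$\Pi$, and call them \emph{inner}. Let $\eps$ further marked points be
\emph{sliding}: such a point approaches $v\in\Pi$ from a normal direction $z$.
The rest are \emph{outer}. Let $\R$ be the space of forms $u_1+u_2$, with $u_1$
linear in $y$ and $u_2\in(y)^2$, which satisfy the original conditions at the
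outer points, together with
\begin{itemize}
\item $u_1(p;v,\cdot\,)=0$ at each inner marked point $(p,v)$;
\item $u_1(p;v,\cdot\,)=0$, $u_1(\,\cdot\,;v,z)=0$ and
$\partial_xu_1(p;v,z)=0$ at each sliding point $(p,v,z)$.
\end{itemize}
The following is a version of the differential Horace method of Alexander and
Hirschowitz.

\begin{Lemma}\label{horace}
For any choice of these data,
$h\le\dim\R+(h(n',d;r,s',t')-\eps)^+$.
\end{Lemma}
\begin{proof}
By semicontinuity we may take the data general. Write
$u=\tau^3u_0+u_1+u_2$ with $u_0$ free of $y$, and place the sliding points at
$(v,\tau^2z)$. As $\tau\to0$, the conditions on $u$, divided by suitable powers
of $\tau$, give $u_1+u_2\in\R$ and the conditions of the case $(n',d;r,s',t')$
on $u_0$. At a sliding point we also have
\[
0=\bigl(u-\textstyle\sum y_i\,\partial u/\partial y_i\bigr)(p;v,\tau^2z)
=\tau^3u_0(p;v)+O(\tau^4).
\]
Hence in the limit $u_0$ vanishes at $\eps$ further general points of
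$\P^{r-1}\times\Pi$.
\end{proof}

In the next lemma a plain point is shared between a hyperplane and its
residual, in the spirit of the method of \cite{HS}.

\begin{Lemma}\label{share}
Let $d\ge2$ and $s=qr+\beta$, where $q\ge1$, $0<\beta<r$ and $\beta+q<n$.
Suppose that $t'=t+q-\binom{n+d-1}{n}\ge0$. If $(n-1,d;r,s,t')$ and
$(n-1,d;r,s,t'+1)$ are regular, then so is $(n,d;r,s,t)$.
\end{Lemma}
\begin{proof}
Let $\Pi$ be a hyperplane. Put on it all marked points $(p_i,v_i)$ and $t'$
plain points, and let $W$ be the resulting space of forms $u_0$ on $\Pi$. Its
dimension is $(\Delta+\beta)^+$. For general $v\in\Pi$ the map
$W\to(\C^r)^*$, $u_0\mapsto u_0(\,\cdot\,;v)$, has maximal rank by hypothesis.
Since the $p_i$ span $\C^r$, there is a set $I$ of $\beta$ indices for which
\[
W_I=\{u_0\in W:u_0(p_i;v)=0\text{ for }i\in I\}
\]
has dimension $\Delta^+$.

Let $\ell_1,\dots,\ell_q$ be general linear forms in $x$ vanishing at $v$ and
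at the $v_i$, $i\in I$. They are independent, because $\beta+q<n$. Let $\ell_0$
be a general linear form in $x$, and $F$ a general form of degree $d-2$. We can
place $t-t'-1$ plain points off $\Pi$, on
$\{F=0\}\cup\{\ell_0=\dots=\ell_q=0\}$, so that the forms of degree $d-1$
through them are $F\cdot\langle\ell_0,\dots,\ell_q\rangle$. Put the last plain
point at $(v,\tau)$, write $u=\tau u_0+y\hat u$, and let $\tau\to0$. In the
limit $u_0\in W$, $\hat u=F\sum\pi_j(p)\ell_j$ with $\pi_j$ linear, and
\[
\hat u(p_i;v_i)=0\quad(i\le s),\qquad u_0(\,\cdot\,;v)+\hat u(\,\cdot\,;v)=0.
\]
The equations with $i\in I$ say that $\pi_0(p_i)=0$. The $qr$ equations with
$i\notin I$ determine $\pi_1,\dots,\pi_q$ from $\pi_0$, since $qr$ general
decomposable tensors form a basis of $\C^r\otimes\C^q$. Finally
$\hat u(\,\cdot\,;v)=F(v)\ell_0(v)\pi_0$. Thus the limit space injects into
$W_I$.
\end{proof}

\section{quadrics}
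In this section $d=2$, and we omit it from the notation. Let $\E$ be the set of
triples $(n;r,s)$ consisting of $(3;4,5)$, $(3;5,6)$, and all $(n;3,s)$ with
$|2s-3n|=1$. These are postponed to \S5.

\begin{Theorem}\label{quadrics}
If $2\le r\le s$ and $(n;r,s)\notin\E$, then $(n;r,s,t)$ is regular for every
$t\ge0$.
\end{Theorem}

\subsection{Two lemmas}
Specialisation to codimension two was used for this problem in \cite{AB1},
following \cite{BO}. We combine it with sliding points.

\begin{Lemma}\label{two}
Let $n\ge3$, and let $j,g,\eps$ be integers such that
\[
2\le j\le\min\{r,s,g\},\quad 0\le\eps\le\min\{j,g-3\},\quad
g\le\min\{n+1,j+t\}.
\]
If $g$ is even and $j<r$, assume also that $2\eps+4\le g\le n$ and $r\le2j$.
Put $\eta=r(2n+1-g)-jn-2(s-j)+\eps$. Then
\[
h(n;r,s,t)\le\eta^++\bigl(h(n-2;r,s-j,t-g+j)-\eps\bigr)^+.
\]
In particular, if the case on the right is regular and $\eta$ lies between $0$
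and $\Delta$ inclusive, then $(n;r,s,t)$ is regular.
\end{Lemma}
\begin{proof}
The case on the right has $\Delta-\eta+\eps$ in place of $\Delta$, which gives
the last assertion. Apply Lemma \ref{horace} with $n'=n-2$, with $\eps$ sliding
points, and with $g-\eps$ outer points of which $j-\eps$ are marked. Mark the
$j$ points which are not inner with $e_1,\dots,e_j$. We must choose the inner
marked points so that $\dim\R\le\eta^+$.

First let $\alpha\le j$, and let $\ell_\alpha(y)$ be the linear form vanishing
on the normal direction of the point marked $e_\alpha$. Then
$f_\alpha\equiv a_\alpha(x)\ell_\alpha(y)$ modulo $(y)^2$, where $a_\alpha$ is
linear and vanishes at the $\eps$ sliding points. If the point marked
$e_\alpha$ is outer, then $f_\alpha$ is $\ell_\alpha$ times a linear form
vanishing at all the outer points. So $m_\alpha=n+1-g$ further general zeros of
$a_\alpha$ force $f_\alpha=0$. If it is sliding, then $m_\alpha=n+2-g$ further
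zeros of $a_\alpha$ leave a space of dimension $g-\eps$, which the outer points
kill. (In both cases $\eps+m_\alpha\le n-1$, because $\eps\le g-3$.) We call
$m_\alpha$ the \emph{demand} of $\alpha$.

Now let $\alpha>j$. Mark $\lfloor(2n+1-g)/2\rfloor$ inner points with
$e_\alpha$. The part of $f_\alpha$ linear in $y$ is then a bilinear form on
$\C^{\lceil(g-3)/2\rceil}\times\C^2$, so the sliding points impose independent
conditions on it. For odd $g$, the outer points now force $f_\alpha=0$, and we
put $m_\alpha=0$. For even $g$ one quadric survives, and we put $m_\alpha=1$.
This quadric is not congruent modulo $(y)^2$ to a multiple of any
$\ell_{\alpha'}$: before imposing the sliding and outer points, such quadrics
form a space of dimension $g/2+2\le g-\eps$, and the outer points kill it.

Consequently, if $\alpha\ne\alpha'$ and one of them is at most $j$, a general
inner point marked $e_\alpha+e_{\alpha'}$ meets one unit of demand of each.
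Indeed, the normal derivatives of $f_\alpha$ and $f_{\alpha'}$ there are
multiples of independent linear forms in $y$, so both must vanish. For even
$g$, pair the colours $\alpha>j$ with distinct colours $\le j$, taking those of
larger demand first. The remaining demands of the $j\ge2$ colours differ by at
most one, so they can be paired off with at most one unit left over. That unit
is met by a point marked $e_\alpha$, which imposes only one condition.

We have obtained $\R=0$ by imposing $\eta+2(s-j)$ conditions at inner points,
two at each except possibly the last. If this used more than $s-j$ points,
removing the last ones removes $\eta$ conditions. Hence $\dim\R\le\eta^+$.
\end{proof}

Consider a block of size $a$, and let $1\le e\le\binom a2$. Take its stars in
decreasing order of size, for as long as the number of edges missing from a
total of $e$ exceeds the size of the next star. Then take the star which has
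exactly the missing size. We call the resulting graph a \emph{packet} of size
$e$, and its number $c$ of stars its \emph{length}. We have $c=1$ if $e<a$, and
otherwise
\begin{equation}\label{length}
e\ge a-1+\tbinom c2 .
\end{equation}

\begin{Lemma}\label{free}
Let $\sigma\ge2$. Let $\Gamma$ be the disjoint union of a graph on $m-\sigma$
vertices and of packets of length less than $\sigma$, whose total size $E$ is
at most $m-2$. If $\sigma=2$, assume that there are at most two packets. Then
$\Gamma$ is free in dimension $m$.
\end{Lemma}
\begin{proof}
Select some components of a graph, with at most $m$ vertices in all, each
having a \emph{centre} adjacent to all its other vertices. Put every vertex
except these centres in a hyperplane $H\subset\C^m$. The products involving a
centre are then independent modulo $\operatorname{Sym}^2H$. So the graph is
free in dimension $m$, provided it is free in dimension $m-1$ after the centres
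are deleted. It suffices to delete all packets in at most $\sigma$ such rounds,
selecting at most $m-i+1$ vertices in round $i$.

A packet of size $e$ has $e+1$ vertices if it is a single star, and at most $e$
otherwise. If $\sigma=2$, select all packets in the first round and their $E$
leaves in the second. If $\sigma\ge3$, divide the single stars as evenly as
possible between the first two rounds, and in both rounds select also the
nontrivial component of every longer packet. Each of these rounds involves at
most $E+1\le m-1$ vertices, and at most $E$ vertices of the packets survive
them. From then on select all that is left of the packets; the number of
vertices drops in every round. A packet of length $c$ has disappeared after
$\max\{c,2\}+1\le\sigma$ rounds.
\end{proof}

\subsection{Proof of Theorem \ref{quadrics}}
Take a counterexample with $n$ minimal, and then $r$ minimal. By Lemmas
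\ref{basic}(c) and \ref{multiple}, we have $k>n$ and $s=qr+\beta$ with $q\ge1$
and $0<\beta<r$.

\medskip\noindent Part I (reductions). Put $\kappa=r(n+3-r)-2s$, so that
\[
\Delta=r\tbinom{r-1}2+\tfrac12\kappa(r+n)-rt .
\]
All members of $\E$ have $\kappa\le1$.

\smallskip
(i) \emph{If $\kappa\ge2$, then $q=1$.} Otherwise take $j=r$,
$g=n+3-\lfloor2s/r\rfloor$, and let $\eps$ be the remainder of $2s$ modulo $r$.
Then $r(g-r)=\kappa+\eps$, so $g>r$ and $g\ge\eps+3$. Moreover $\eta=0$, and
$(n-2;r,s-r)$ has the same $\kappa$. Lemma \ref{two} gives regularity for
$t\ge g-r$. Since $\Delta\ge0$ for $t=g-r$, it follows for all $t$.

\smallskip
(ii) \emph{If $r\le3$, then $\kappa\ge2$.} If $r=2$ and $\kappa<2$, then the
marked points span $V$. The linear form $u(\,\cdot\,;Q_i,Q_j)$ vanishes at both
$p_i$ and $p_j$, so $u=0$. If $r=3$, then $\kappa=3n-2s\ne0,\pm1$. If
$\kappa\le-2$, then $s>3\lceil n/2\rceil$, and already
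$h(n;3,3\lceil n/2\rceil,1)=0$ by Lemma \ref{multiple}.

\smallskip
(iii) \emph{We have $n\ge4$.} Since $k>n$, we have $s\le\binom{n+1}2$. For
$n\le3$ this leaves $(3;2,3)$ and $(3;4,6)$. The first is regular by Lemma
\ref{two} with $(j,g,\eps)=(2,3,0)$ and Lemma \ref{basic}(a),(c). The second
splits into two copies of the first.

By Lemma \ref{basic}(a) we may now change $s$ and $t$ so that
\begin{equation}\label{critical}
-n<\Delta<r,\qquad\text{and}\qquad\Delta>-r\ \text{ if }t>0.
\end{equation}
For $r\le3$ only $t$ has to change, by (ii), so we stay outside $\E$. Write
$k=qn+\rho$. Then $\Delta=r\rho-\beta n$ and $1\le\rho\le n$.

\smallskip
(iv) \emph{There is no nontrivial splitting with all $r_i\ge2$.} By minimality,
some part would lie in $\E$. Then $n\ge5$ is odd, $r\ge5$, and $3k-s_in>-n$
with $2s_i\ge3n-1$. Hence $k>n(n-1)/2$, and $sn>r(k-1)$ gives $s>5(n-1)/2$.
This contradicts $s+k\le N$.

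It follows that $\gcd(r,\beta)=1$. Also $r\le n+1$, as otherwise we could split
off $(n,k)$. If $r=n+1$ and $|\Delta|\ge2$, choose $r_1\in[2,n-1]$ with
$r_1|\Delta|\equiv0$ or $1$ modulo $n$. Since $k\equiv\Delta$ modulo $n$, we
could split off a part with $r_1k-s_1n$ equal to $0$ or to the sign of
$\Delta$. So $\Delta=\pm1$ when $r=n+1$. Using \eqref{critical}, we have either
\begin{equation}\label{range}
r\le n,\ \ \beta\le\rho<n,\qquad\text{or}\qquad
r=n+1,\ \ (\rho,\beta)\in\{(1,1),(n-1,n)\}.
\end{equation}

\smallskip
(v) \emph{We have $(n,k)\ne(4,5)$.} Otherwise $s=r+1\le6$. Take as the ten
points a basis $v_i$ ($i\in\mathbb Z/5$) and the sums $v_{i-1}+v_i+v_{i+1}$.
The quadrics through them are
$\sum a_ix_ix_{i+1}-\sum(a_{i-1}+a_i)x_{i-1}x_{i+1}$, and such a quadric is
singular at $v_i$ exactly when $a_j=0$ for all $j\ne i+2$. If $r\le4$, mark
$r+1$ of the $v_i$. Each coefficient $a_j(p)$ of $u$ vanishes at $r$ general
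vectors, so $u=0$. For $r=5$, split as $(4,5)+(1,1)$.

\smallskip
(vi) \emph{Put $b=n-2q$. Then $r\ge\max\{4,b+2\}$ and $b\ge1$.} Suppose that
$q=1$ and $r<n$. If $n\ge5$, then $t\ge N-4n+4\ge n$, and Lemma \ref{share}
applies. If $n=4$, the remaining values of $(r,s,k)$ are $(2,3,6)$, where Lemma
\ref{share} applies; $(3,4,6)$, which splits as $(2,3)+(1,1)$; and $(3,5,6)$,
$(3,5,7)$, where Lemma \ref{two} applies with $(j,g,\eps)=(2,5,2)$. Hence $q=1$
implies $r\ge n=b+2$. If $q\ge2$, then $r\ge4$ by (i) and (ii), and $r\ge b+2$
because $\kappa=r(b+3-r)-2\beta<2$. Finally
\begin{equation}\label{tformula}
0\le t=N-q(n+r)-\rho-\beta=(b+3-r)q+\tfrac12(b+1)(b+2)-\rho-\beta,
\end{equation}
and the first expression is negative if $r\ge4$ and $2q\ge n$.

\medskip\noindent Part II (balancing the colours). Put $C=\binom{q+1}2$ and
$\lambda=\min\{n-\rho,C\}$. We show that the case is regular if
\begin{equation}\label{enough}
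\lambda=n-\rho\qquad\text{or}\qquad\beta\lambda\ge(r-\beta)\rho.
\end{equation}
Take $\beta$ blocks of size $q+1$ and $r-\beta$ of size $q$, indexed
cyclically. Give each colour $\alpha$ a type and a \emph{surplus} $\xi_\alpha$
as follows, where $\sigma_\alpha=n+1-|P_{\alpha-1}|-|P_\alpha|$.
\[
\begin{array}{c|cccc}
\text{type}&1&2&3&4\\ \hline
(|P_{\alpha-1}|,|P_\alpha|)&(q,q)&(q+1,q)&(q,q+1)&(q+1,q+1)\\
\xi_\alpha&-\rho&q-\rho&\lambda-q&\lambda\\
\sigma_\alpha&b+1&b&b&b-1
\end{array}
\]
Arrange the blocks so that types 1 and 4 do not both occur. Since
$\lambda+\rho\ge\min\{n,C+1\}\ge2q$, the surplus is a nondecreasing function of
the type. Hence any two surpluses differ by at most $n-q$.

We have $\sum\xi_\alpha=\beta\lambda-(r-\beta)\rho$. Choose integers
$\xi'_\alpha$ between $0$ and $\xi_\alpha$ with sum zero, changing only
positive terms if $\sum\xi_\alpha\ge0$, and only negative terms otherwise. It
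suffices to colour the stars so that
\begin{equation}\label{goal}
|\Gamma_\alpha|=\tbinom{|P_{\alpha-1}|}2-\xi'_\alpha,\qquad
\Gamma_\alpha\text{ is free in dimension }m_\alpha=n+1-|P_\alpha|.
\end{equation}
Indeed, Lemma \ref{edges} then gives $h\le\sum\delta_\alpha^+$, where
$\delta_\alpha=\xi'_\alpha-\xi_\alpha$ for types 1 and 2, and
$\delta_\alpha=\xi'_\alpha-\xi_\alpha-(n-\rho-\lambda)$ for types 3 and 4.
These numbers have sum $\Delta$, and by \eqref{enough} they are all $\ge0$ or
all $\le0$.

\smallskip
\emph{The colouring.} Start by giving colour $\alpha$ to all stars of
$P_{\alpha-1}$. If all $\xi'_\alpha$ vanish, we are done. Otherwise rotate the
indices so that $\xi'_1>0$ and all sums $\xi'_1+\dots+\xi'_\alpha$ are
nonnegative. Call $\alpha$ a \emph{receiver} if $\xi_\alpha<0$. We go through
$\alpha=1,\dots,r$, keeping a stock of uncoloured packets.
\begin{itemize}
\item If $\alpha$ is not a receiver, it cuts a packet of size $\xi'_\alpha$
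from $P_{\alpha-1}$ and puts it in stock.
\item A receiver takes packets from the stock, oldest first, and gives them its
colour. It takes one if there is any, and continues until their total size is
at least $-\xi'_\alpha$. It then cuts from $P_{\alpha-1}$ a packet whose size
is the excess, and puts it in stock.
\end{itemize}
Packets of size zero are ignored. After step $\alpha$ the stock has
$\xi'_1+\dots+\xi'_\alpha$ edges, so it never runs short and it ends empty.

An excess is at most the size of the last packet taken, so no packet is larger
than $\xi^*=\max\xi_\alpha\le C$. If type 1 occurs then $\xi^*=\lambda-q$, and
if type 3 is a receiver then $\xi^*\le q-1$. Thus
\begin{equation}\label{small}
e\le\max\{\lambda-q,\,q-1\}\le\tbinom q2
\end{equation}
for every packet of size $e$ cut from a block of size $q$. In particular all
the cuts are possible. A receiver takes at most $\xi^*-\xi_\alpha-1$ edges.
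This is at most $n-q-1$, and at most $q-1$ for type 3. In either case it is at
most $m_\alpha-2$.

No colour may take a packet from its own block. This could only happen if
colour $r$ took the first packet, so that $r$ is the only receiver. It then has
type 1 or 2. If it has type 2, then $\beta=r-1$ and $\xi_1=\lambda-q>0$. By
(vi), $\Delta=n-r(n-\rho)\le n-r(q+1)\le-n$, contrary to \eqref{critical}. So
it has type 1, and
\begin{equation}\label{conflict}
r=2\beta+1,\qquad 2\le\beta\le\rho\le q.
\end{equation}
In this situation we change the rule: colour 2, which has type 2, takes the
first packet, and cuts one of size $\xi'_1+\xi'_2\le C$ from $P_1$. Colours $2$
and $r$ then take at most $\lambda-q$ and $\rho$ edges respectively, which is
again at most $n-q-1=m_\alpha-2$.

\smallskip
\emph{Freeness.} If $\alpha$ takes no packet, then $\Gamma_\alpha$ is free
because $\sigma_\alpha\ge0$. For the other colours we check the remaining
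hypotheses of Lemma \ref{free}. The packets come from distinct blocks and have
size at most $n-q-1=q+b-1$. By \eqref{length} their lengths satisfy
$\binom c2\le b$. If $\rho\ge2$, then \eqref{length} and \eqref{small} give
$\binom c2\le b-1$. A colour of type 2 or 3 takes packets only if $\rho>q$ or
\eqref{conflict} holds, and then $\rho\ge2$. Hence $c<\sigma_\alpha$ whenever
$\sigma_\alpha\ge3$. This leaves $b=1$, and types 2 and 3 with $b=2$. Note that
for $r=4$ a colour takes at most two packets.

If $b=1$, then $q\ge2$, and \eqref{tformula} gives $r=4$, $\beta=1$,
$\rho\le2$. Only type 1 takes packets, and it has $\sigma_\alpha=2$. The
packets have size at most $q-1$ if $\rho=2$, and at most $2$ if $\rho=1$ (the
negative surpluses then add up to $-2$). So they are single stars.

Let $b=2$. If $\rho=q+1$ we could split off $(2,2q+1)$, contrary to (iv). If
$\rho\ge q+2$, then $\beta>r/2$ by \eqref{critical}, and \eqref{range},
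\eqref{tformula} give $r=4$. As $\lambda\le q$, all packets are single stars by
\eqref{small}. Finally, if \eqref{conflict} holds, then \eqref{tformula} gives
$r=5$. Colour 2 takes one packet, of size at most $q+2-\rho$, which is a single
star if $\rho\ge3$. If $\rho=2$, then $t=2$ and \eqref{critical} forces $q=2$,
so the packet is one edge. This proves \eqref{goal}.

\medskip\noindent Part III (the remaining cases). Since \eqref{enough} fails,
\begin{equation}\label{left}
1\le\beta\le\rho<n-C,\qquad(r-\beta)\rho>\beta C.
\end{equation}
In particular $\beta+q<n$, and $(n-1;r,s)\notin\E$ by (v) and (vi). Lemma
\ref{share} therefore shows that $t\le n-q$. By \eqref{range}, \eqref{tformula}
and \eqref{left}, this gives
\[
n^2-(4q+3)n+2q^2+4q+6\le0\quad\text{if }r\le n,
\]
and $n^2+n-2\le4qn$ if $r=n+1$. In either case $C+2\le n\le4q$, so $q\le6$ and
$n\le24$.

In this range we list the solutions of \eqref{range} and \eqref{left} with
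$r\ge4$, $\gcd(r,\beta)=1$, $-n<r\rho-\beta n<r$ and $0\le t\le n-q$. One of
them is $(n;r,s,t)=(6;7,15,0)$. It is regular by Abo's theorem \cite{A} that
$(\P^n\times\P^n,\mathcal O(1,2))$ has no defective secant variety. The others
appear below, each with integers satisfying the hypotheses of Lemma \ref{two}.
{\small
\[
\begin{array}{l|l|l||l|l|l}
n;r,s&t&j,g,\eps&n;r,s&t&j,g,\eps\\ \hline
6;5,11&3,4&5,5,2&12;12,41&9&9,11,4\\
6;6,13&2&4,6,0&13;11,45&6&8,11,2\\
7;7,16&4&5,7,1&13;12,49&2,3&9,11,5\\
7;7,17&2&5,7,3&14;13,53&9,10&11,11,4\\
7;8,17&4&6,7,0&14;13,54&7,8&11,11,6\\
9;7,22&4&6,7,2&14;14,57&6&10,13,10\\
9;8,25&1,2&7,7,3&14;14,59&2&10,12,0\\
10;9,28&6,7&7,9,4&14;15,61&2&11,12,0\\
10;9,29&4,5&7,9,6&15;15,64&8&11,13,1\\
10;10,31&4&8,9,6&15;16,65&10&10,15,4\\
10;10,33&0&8,8,0&18;17,86&12,13&13,15,6\\
10;11,34&1&8,9,0&18;18,91&8&14,15,10\\
11;10,33&8&6,11,0&18;19,96&3&13,16,1\\
11;11,35&8&7,11,1&19;19,98&14&11,19,3\\
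11;11,36&6&7,11,3&19;20,101&13&14,17,0\\
11;11,37&4&7,11,5&23;24,145&16&16,21,2\\
11;12,37&7&8,11,2&&&
\end{array}
\]}
In every entry $\eta=0$, except for $(14;15,61)$, where $\eta=\Delta=1$. The
case $(n-2;r,s-j,t-g+j)$ is regular by the minimality of $n$. Hence there is no
counterexample. \qed

\section{forms of higher degree}
Now let $d\ge3$, and put
\[
w=r+n,\quad N'=\tbinom{n+d-1}{d},\quad M=\tbinom{n+d-1}{d-1},\quad
M'=\tbinom{n+d-2}{d-1}.
\]
We apply Lemma \ref{horace} to a hyperplane $\Pi$, in such a way that
\begin{equation}\label{trace}
rN'=s'(w-1)+rt'+\eps,\qquad(n-1,d;r,s',t')\text{ is regular}.
\end{equation}
Then $h\le\dim\R$. Write the elements of $\R$ as $y\hat u$. A sliding point
imposes on $\hat u$ all but one of the $w$ conditions of a marked point on
$\Pi$. Let $\M$ be the space of all $\hat u$ satisfying the conditions at the
sliding and outer points. The case is regular provided that
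\begin{itemize}
\item[(H1)] $\M$ has its expected dimension $(\Delta+s')^+$;
\item[(H2)] no nonzero form of bidegree $(1,d-2)$ satisfies the conditions at
the outer points.
\end{itemize}
Indeed, by (H2) the space $\M$ restricts injectively to $\P^{r-1}\times\Pi$,
and $\R$ is cut out in it by $s'$ general points of this variety.

\begin{Proposition}\label{many}
Let $d\ge3$, $r\le n<k$ and $t\ge r+n-2$. Then $(n,d;r,s,t)$ is regular.
\end{Proposition}
\begin{proof}
We use induction on $n+d$. By Lemmas \ref{basic} and \ref{multiple} we may
assume that $r\ge2$, $-n<\Delta<r$, and $s=qr+\beta$ with $q\ge1$,
$0<\beta<r$; these reductions only increase $t$. Then $k=qn+\rho$ with
$0<\rho<n$.

Take $\eps=0$, $s'=mr$ and $t'=N'-m(w-1)$. Call $m$ \emph{admissible} if
$0\le m\le q$, $t'\ge0$ and
\begin{equation}\label{adm}
t-t'=M-\rho-\beta-m-(q-m)w\ge0.
\end{equation}
Inequality \eqref{adm} holds for $m=\lfloor N'/(w-1)\rfloor$, since $t\ge w-2$.
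It also holds for $m=q$, since $q\le N/w\le\frac{n+3}{3(n+2)}M\le M-2n+2$. So
the smaller of these two values, say $m_1$, is admissible.

For every admissible $m$, \eqref{trace} holds by Lemma \ref{multiple}. So does
(H2): after unmarking $\beta$ outer points we have a case of Lemma
\ref{multiple} whose $\Delta$ is $r(\rho+m-M')$, and
$m\le\frac{n+2}{3(n+1)}M'\le M'-n+1$. It remains to choose $m$ so that (H1)
holds, that is, so that
\begin{equation}\label{residual}
(n,d-1;r,s-mr,t-t')
\end{equation}
is regular. The value of $k$ for this case is $(q-m)n+\rho+m$.

Let $d\ge4$. If $q\ge n-1$, take $m=m_1$. Since $N'\ge(n-1)(2n-1)$, we have
$m\ge n-1$, and \eqref{residual} splits into parts $(1,q-m)$ and $(1,q-m+1)$,
which are regular by Theorem \ref{AH}. If $q\le n-2$, take $m=0$. Then
$t-t'=M-s-k\ge\binom{n+3}3-2n(n-1)\ge2n-2$, and the induction hypothesis
applies.

Let $d=3$, and take the least admissible $m$. If $m=q$, then $\rho+q\ge n$,
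since otherwise $q-1$ would be admissible, as $M\ge4n-3$. So Lemma
\ref{basic}(c) applies. If $m<q$, then Theorem \ref{quadrics} applies, unless
$r=3$ and $q-m=(n-1)/2$. In that case \eqref{adm} gives $m\le(n+1)/2$. For
$n\ge5$ it follows that $m+1$ is admissible and less than $q$, and Theorem
\ref{quadrics} applies to it.

For $n=r=3$ we have $k=s\in\{4,5,7,8\}$. The value $m=q$ is admissible, and
$\rho+q\ge3$ unless $s=4$. Lemma \ref{share} reduces this last case
$(3,3;3,4,12)$ to $(2,3;3,4,3)$, which splits as $(2,3)+(1,1)$, and to
$(2,3;3,4,4)$, which has $k=n$.
\end{proof}

\begin{Theorem}\label{higher}
If $d\ge3$ and $2\le r\le s$, then $(n,d;r,s,0)$ is regular, unless
$(n,d,r,s)=(2,3,2,5)$.
\end{Theorem}
\begin{proof}
For $r=2$ this is proved in \cite{BBC}. Let $r\ge3$, and use induction on $n$.
By Lemmas \ref{basic} and \ref{multiple} we may assume that $|\Delta|<w$, $k>n$
and $r\nmid s$.

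\smallskip\noindent Part I (large $r$). Suppose that $r\ge n+2$, or that
$r=n+1$ and $d\ge4$. Since $\binom{n+3}3\ge(n+1)(2n-1)$ and
$\binom{n+4}4\ge4n^2-1$, we have
\[
s-k=2s-N>N(r-n)/w-2\ge2n-3.
\]
Write $r=\sum r_i$ with $r_i\le n$, all but one of the $r_i$ being equal to
$n$. If $\Delta\ge0$, there is a splitting with $s_i\le r_ik/n$. If $\Delta<0$,
take $s_i=\lceil r_ik/n\rceil$ and unmark the other points. Every part has at
least $s-k\ge2n-2$ plain points, so Proposition \ref{many} applies.

From now on let $t'=0$, and define $s'$ and $0\le\eps\le w-2$ by the equation
in \eqref{trace}. The regularity required there holds by induction. The number
of outer points is $s''=s-s'-\eps$. For (H1) it suffices that $s-s'$ marked
points, $\eps$ of them on $\Pi$, impose independent conditions in degree $d-1$.
Note that
\begin{equation}\label{slack}
rM-(s-s')w=\Delta+s'-\eps.
\end{equation}

\smallskip\noindent Part II ($d\ge4$ and $3\le r\le n$). We have
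\begin{equation}\label{ineq}
\Delta+s'-\eps\ge(r-1)n,\qquad\Delta+s'+\eps(w-1)-rM'\le-(r-1)n.
\end{equation}
Since $s'\le\frac3{10}rM'$, these follow from
\[
N'\ge(w-1)\bigl(n+2+\tfrac{n-3}r\bigr),\qquad
\tfrac7{10}M'\ge\tfrac{(w-1)^2}r+n.
\]
The right sides are convex in $r$. Substituting $r=3$ and $r=n$ shows that both
hold unless $(n,d)$ is $(3,4)$, $(3,5)$ or $(4,4)$. In those cases
$(r,s,s',\eps)$ is $(3,17,9,0)$, $(3,28,12,3)$ or $(4,35,20,0)$ respectively,
and \eqref{ineq} holds too.

The left side of the second inequality in \eqref{ineq} is the value of $\Delta$
for $(n,d-2;r,s'',0)$. So (H2) follows from Lemma \ref{multiple}, after
unmarking at most $r-1$ points.

For (H1), mark the $s-s'$ points cyclically with $e_1,\dots,e_r$, starting with
those on $\Pi$. Suppose that a colour has $a$ points, $o$ of them on $\Pi$. By
\eqref{slack} and \eqref{ineq}, we have $an+s-s'\le M$ and $aw\le M+r-1$. Put
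$e=1$ if $r=3$, and $e=2$ otherwise. Then $o+e\le n$, $\eps-o\le en$, and
\[
M-a(n+1)\ge\tfrac{r-1}{w}(M-n-1)\ge\tfrac{(r-1)n(n+5)}{6w}(n+1)>e(n+1).
\]
Any $n$ points lie on a hyperplane. Hence, by Lemma \ref{basic}(d), the $a$
singular points and $e$ further general singular points on $\Pi$ impose
independent conditions in degree $d-1$. The forms singular at the $a$ points
therefore restrict to a space of dimension at least $en$ on $\Pi$. So the other
$\eps-o$ points on $\Pi$ impose independent conditions on them. The remaining
points do so as well, being general. This proves (H1).

\smallskip\noindent Part III ($d=3$ and $3\le r\le n+1$). Here (H2) holds as
soon as $s''\ge r$. If $r=3$, then $s=\binom{n+2}2$, $s'=\binom{n+1}2$,
$\eps=0$ and $s''=n+1$. Condition (H1) follows from Theorem \ref{quadrics}; for
$n=3$ we first split $(3,4)$ as $(2,3)+(1,1)$.

Let $r\ge4$. The cases with $n\le4$, or with $n=6$ and $r=4,7$, split into
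parts covered by Proposition \ref{many}:
\[
\begin{array}{l|l||l|l}
n,r,s&\text{splitting}&n,r,s&\text{splitting}\\ \hline
3,4,11&3(1,3)+(1,2)&6,4,33&(2,17)+(2,16)\\
4,4,17&(2,9)+(2,8)&6,4,34&2(2,17)\\
4,4,18&2(2,9)&6,7,45&3(2,13)+(1,6)\\
4,5,19&4(1,4)+(1,3)&6,7,46&2(3,19)+(1,7)
\end{array}
\]
In all other cases we claim that
\begin{equation}\label{cubic}
s'\ge2w-3,\qquad s''\ge r,\qquad(s-s')(w-1)\le rM'\ \text{ if }\eps>n.
\end{equation}
For $5\le n\le15$ this is checked by substituting the values of $s,s',\eps$. In
general the three assertions follow, respectively, from
\begin{gather*}
rN'\ge(w-1)(2w-3),\\
\frac{rN}w-\frac{rN'}{w-1}=\frac{r(n+1)(n+2)(2n+3r-3)}{6w(w-1)}\ge2r+n-2,\\
rN/w\ge r(n+1)+2w-3.
\end{gather*}
These hold for $n\ge16$. By convexity, the first and third need only be checked
for $r=4$ and $r=n+1$. For $r=4$ the second reads $n^3-9n^2-100n-180\ge0$. For
$r\ge5$, bound its left side below by $r(n+1)(n+2)/(3w)$ and check $r=5$ and
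$r=n+1$.

Now (H2) holds, and \eqref{slack} is nonnegative. If $\eps\le n$, the $s-s'$
points are general, and (H1) follows from Theorem \ref{quadrics}. If $\eps>n$,
specialise all of them to $\Pi$. The conditions along $\Pi$ are independent by
\eqref{cubic} and Theorem \ref{quadrics}. The normal derivatives impose
$s-s'\le rn$ general point conditions on the forms of bidegree $(1,1)$ on
$\P^{r-1}\times\Pi$, and these too are independent. This proves (H1).
\end{proof}

\section{exceptional cases}
It is shown in \cite[\S4]{CC} that $\Sigma(2,3,2,5)$ and $\Sigma(3,2,5,6)$ have
deficiency one. The case $(3,2;4,5,0)$ splits as $(2,3)+(2,2)$, so it is
regular. In view of Theorems \ref{quadrics} and \ref{higher}, the next
proposition completes the proof of Theorem \ref{main}. The second case is
discussed in \cite{O}, from which we take the lower bound; we include a proof
for completeness.

\begin{Proposition}
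Let $n\ge3$ be odd. If $2s=3n-1$, then $\Sigma(n,2,3,s)$ is not deficient. If
$2s=3n+1$, it has codimension one in $G(3,S_2)$. $($In the second case
$N_1-N_2=(n-3)/2$.$)$
\end{Proposition}
\begin{proof}
Part I (upper bounds). Lemma \ref{two} with $(j,g,\eps)=(3,3,0)$ gives
\[
h(n,2;3,s,0)\le(3n-2s)^++h(n-2,2;3,s-3,0).
\]
By Lemma \ref{basic}(c), $h(1,2;3,1,0)=5$ and $h(1,2;3,2,0)=1$. Hence
$h\le(n+9)/2=\Delta$ in the first case, and $h\le1$ in the second.

Part II (the equation). To three quadrics with matrices $A_1,A_2,A_3$ attach
the matrix
\[
\begin{bmatrix}0&A_3&-A_2\\-A_3&0&A_1\\A_2&-A_1&0\end{bmatrix}.
\]
It has rank at most two if the quadrics are multiples of one square. So it has
rank at most $2s<3(n+1)$ on $\Sigma$. On the other hand, if $A_3$ is the
identity, it is invertible exactly when $A_1A_2-A_2A_1$ is. As $n+1$ is even,
this can be arranged with diagonal blocks of size two. Hence $\Sigma$ is not
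dense.
\end{proof}

\section{Questions}
1. When $N_1=N_2$ and $\delta(\Sigma)=0$, a general system of $r$ forms has
finitely many representations by $s$ powers. Theorem \ref{main} says exactly
when this occurs. Can the degenerations above be used to count the
representations?

2. The conjecture of \cite{AB2} also covers the bidegrees $(2,d)$, about which
we have proved nothing. In Horace's method their residual problems have
bidegree $(1,d)$. Is Theorem \ref{main} enough to start that induction?

3. The redundancy exploited in Lemma \ref{edges} is also present for
skew-symmetric and for rectangular matrices. Does the same balancing determine
the generic rank of systems of such matrices?

\end{document}
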